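\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\no}[1]{\left\| #1 \right\|}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\fk}{\mathsf k}
\newcommand{\fb}{\mathsf b}
\newcommand{\fs}{\mathsf s}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[The wavemaker problem for the defocusing NLS equation]{The Wavemaker Problem for the Defocusing \\ Nonlinear Schr\"odinger Equation in One and Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
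The long-time behavior of the defocusing nonlinear Schr\"odinger equation with Dirichlet data asymptotic to $ae^{i\omega t}$ is determined for every amplitude and for arbitrarily large initial data. For the cubic equation on the half-line and every $\omega\neq0$, it is proved that the unknown Neumann value is $ce^{i\omega t}+o(1)$, with a square integrable remainder and an explicit constant $c=c(a,\omega)$. For $\omega=0$, the convergence holds in the mean. Asymptotic periodicity of the Neumann value has been the standing hypothesis of the inverse scattering approach to this problem. Three regimes occur: a supersonic plane wave, a choked flow whose mass flux does not depend on $a$, and an evanescent state. The main estimate does not use integrability. It gives the same conclusions, with convergence in $L^2$ in time, on the half-plane with a periodic transverse variable and, when $\omega<0$, for every power nonlinearity. Large perturbations of plane waves on the spatial quarter-plane are also treated.
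\end{abstract}

\maketitle

\section{Introduction}

The nonlinear Schr\"odinger (NLS) equation governs the envelope of a weakly nonlinear wave train, and in the laboratory such a train is usually produced by a source oscillating at one end of the medium. This paper determines the long-time behavior of the corresponding initial-boundary value problem, known as the \emph{wavemaker problem}, in the defocusing case:
\begin{equation}\label{ibvp}
\begin{aligned}
&iu_t+u_{xx}+u_{yy}=|u|^{\alpha-1}u,\quad (x,y)\in\Omega:=\R_+\times\T,\ t>0,\\
&u(x,y,0)=u_0(x,y),\\
&u(0,y,t)=e^{i\omega t}\big(a+h(y,t)\big).
\end{aligned}
\end{equation}
Here $\alpha>1$, $a>0$, $\omega\in\R$, and $\T$ is a circle of any length, with its measure normalized to one. Data independent of $y$ give the problem on the half-line. We write $\Gamma=\{x=0\}$ and $\Omega_L=\Omega\cap\{x<L\}$. The function $h$ is a transient, which allows, for instance, a start from $u_0=0$. We assume that
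\begin{equation}\label{data}
\begin{gathered}
u_0\in H^2(\Omega),\quad h\in C^2([0,\infty);H^2(\T)),\quad u_0(0,y)=a+h(y,0),\\
\eps(t):=\no{h(t)}_{H^1(\T)}+\no{h_t(t)}_{L^2(\T)}\in L^1(\R_+)\cap L^\infty(\R_+).
\end{gathered}
\end{equation}
No smallness is required of any of the data.

The well-posedness of such problems has been studied extensively. Global solutions were constructed by Carroll and Bu \cite{cb} and by Strauss and Bu \cite{sb}. The low-regularity theory was developed on the half-line in \cite{ho,fhm,bsz} and on the half-space in \cite{rsz,au,hm}; see \cite{fll} for recent global results. Mantzavinos and \"Ozsar\i\ \cite{mo}, whose work is our starting point, carried the local theory to the spatial quarter-plane. These results provide a solution, but they do not describe what becomes of it when the boundary keeps forcing the medium.

The main obstacle is the unknown Neumann value $u_x|_\Gamma$. For the linear equation, the unified transform of Fokas eliminates it by means of the global relation, as in Appendix A of \cite{mo}, and the linear wavemaker problem can be analyzed in this way \cite{mmh}. For the integrable cubic equation on the half-line, the unified transform leads to a Riemann--Hilbert problem \cite{fis} whose formulation requires both boundary values. Before it can be used for large times, one must therefore know how the Neumann value behaves. For decaying Dirichlet data in the defocusing case, this was addressed by Antonopoulou and Kamvissis \cite{ak}.

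For periodic data, the question goes back to the water tank experiments of Bona, Pritchard and Scott \cite{bps}; see also \cite{bf}. Boutet de Monvel, Its and Kotlyarov \cite{bik} computed the asymptotics of the focusing cubic equation under the hypothesis that the Neumann value approaches $ce^{i\omega t}$, for which there is numerical evidence \cite{bksz}. Lenells and Fokas verified asymptotic periodicity to third order in a small-amplitude expansion \cite{lf12} and studied which periodic pairs of boundary values can occur \cite{lf15}. For the defocusing cubic equation, Lenells \cite{le} showed that \emph{if} the Neumann value approaches $ce^{i\omega t}$ fast enough, then $(a,\omega,c)$ lies in one of five families. Solutions with the plane wave behavior of one family were constructed by Riemann--Hilbert methods in \cite{fr,flq}. To our knowledge, it has remained open whether the solution with \emph{given} initial and Dirichlet data has an asymptotically periodic Neumann value, and which $c$ it selects. We answer both questions in the defocusing case.

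To state the results, let $\sigma=\frac{\alpha-1}2$ and, for $\rho,\beta\geq0$,
\begin{equation*}
F(\rho)=\frac{\rho^{\sigma+1}}{\sigma+1},\qquad F^*(\beta)=\frac{\sigma\beta^{1+1/\sigma}}{\sigma+1},\qquad \F(\rho,\beta)=F(\rho)-\beta\rho+F^*(\beta).
\end{equation*}
By Young's inequality, $\F\geq0$, with equality only for $\beta=\rho^\sigma$. In the cubic case, $\F=\frac12(\rho-\beta)^2$. For $\omega<0$, define a density and a wavenumber by
\begin{equation}\label{far}
r_\infty=\min\Big\{a^2,\Big(\frac{2|\omega|}{\sigma+2}\Big)^{1/\sigma}\Big\},\qquad k_\infty=\sqrt{|\omega|-r_\infty^\sigma},
\end{equation}
and for $\omega\geq0$ let $r_\infty=k_\infty=0$. In both cases, set
\begin{equation*}
m=k_\infty r_\infty,\qquad \Pi_\infty=2k_\infty^2r_\infty+\sigma F(r_\infty),\qquad Q(r)=rF(r)+\omega r^2+\Pi_\infty r-m^2.
\end{equation*}
The limiting profile is the solution $U(x)$ of
\begin{equation}\label{U}
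U''=\big(|U|^{2\sigma}+\omega\big)U,\qquad U(0)=a,\qquad U'(0)=c:=\frac{-\sqrt{Q(a^2)}+im}{a};
\end{equation}
see Lemma \ref{U-l}. Finally, for $\omega<0$, let $s_\infty=\sqrt{2\sigma r_\infty^\sigma}$, $\xi_0=2k_\infty-s_\infty$ and $\xi_1=2k_\infty+2s_\infty/\sigma$. By \eqref{far}, $\xi_0\geq0$. The \emph{rarefaction wave} is
\begin{equation}\label{fan}
\fk(\xi)=k_\infty+\frac{\xi-\xi_0}{\sigma+2},\qquad \fb(\xi)=\frac{\sigma(\xi_1-\xi)^2}{2(\sigma+2)^2},\qquad \xi_0\leq\xi\leq\xi_1,
\end{equation}
extended continuously by constants outside $[\xi_0,\xi_1]$. Note that $\fb(\xi_0)=r_\infty^\sigma$.

\begin{theorem}[Long-time asymptotics for the wavemaker problem]\label{main-t}
Let $\alpha>1$, $a>0$ and $\omega\in\R$, with $\alpha=3$ if $\omega>0$. Under the assumptions \eqref{data}, problem \eqref{ibvp} has a unique solution $u\in C([0,\infty);H^2(\Omega))\cap C^1([0,\infty);L^2(\Omega))$, and the following hold for all $L>0$ and $2\leq p<\infty$.

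\smallskip
\noindent\textnormal{(i)} If $\omega\neq0$, then
\begin{equation}\label{main-i}
\int_0^\infty\no{u_x(t)-ce^{i\omega t}}_{L^2(\Gamma)}^2dt<\infty,\qquad \lim_{t\to\infty}\no{u(t)-e^{i\omega t}U}_{L^p(\Omega_L)}=0.
\end{equation}
\textnormal{(ii)} If $\omega<0$, then $\no{u(t)}_{L^2(\Omega)}^2=2mt+O(\sqrt t)$ as $t\to\infty$, and
\begin{equation}\label{main-ii}
\sup_{t\geq1}\int_\Omega\Big(\big|u_x-i\fk(x/t)u\big|^2+|u_y|^2+\F\big(|u|^2,\fb(x/t)\big)\Big)<\infty.
\end{equation}
\textnormal{(iii)} If $\omega=0$, then
\begin{equation*}
\lim_{T\to\infty}\frac1T\int_0^T\Big(\no{u_x(t)-c}_{L^2(\Gamma)}^2+\no{u(t)-U}_{L^2(\Omega_L)}^2\Big)dt=0.
\end{equation*}
\end{theorem}

In the setting of \cite{le}, the convergence also holds pointwise in time.

\begin{theorem}[Dirichlet-to-Neumann map for cubic NLS on the half-line]\label{dn-t}
Let $\alpha=3$, $a>0$ and $\omega\neq0$. Suppose that the data \eqref{data} are independent of $y$ and that $h''\in L^1(\R_+)$. Then $e^{-i\omega t}u(t)\to U$ in $C^1([0,L])$ for every $L>0$. In particular, $u_x(0,t)=ce^{i\omega t}+o(1)$ as $t\to\infty$, where
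\begin{equation}\label{table}
c=\begin{cases}
ia\sqrt{-\omega-a^2}, & \omega\leq-\frac32a^2,\\[1mm]
-\dfrac{1}{\sqrt2\,a}\Big(a^2+\dfrac{2\omega}3\Big)^{3/2}+\dfrac{2i}{a}\Big(\dfrac{|\omega|}3\Big)^{3/2}, & -\frac32a^2<\omega<0,\\[3mm]
-a\sqrt{\omega+\frac12a^2}, & \omega>0.
\end{cases}
\end{equation}
\end{theorem}

After $u$ is divided by $\sqrt2$, the values \eqref{table} are branches of three of the families in \cite{le}. No other value in those families arises from data satisfying \eqref{data}.

The three regimes are best understood by viewing the NLS equation as a gas with density $|u|^2$, velocity twice the wavenumber and sound speed $\sqrt{2\sigma}\,|u|^\sigma$. In the first regime, the boundary emits a supersonic plane wave. In the second, the flow is \emph{choked}: a boundary layer lowers the density to its sonic value, and the mass flux $2m$ does not depend on $a$. In particular, the outgoing subsonic plane waves, which exist for $-\frac32a^2<\omega<-a^2$, are never selected. In the third regime, $U$ is evanescent. In the first two, the solution occupies a region of length comparable to $t$, and \eqref{main-ii} describes it throughout this region with a bounded error.

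The method also applies on the domain of \cite{mo}. If the medium is already in motion at infinity, subsonic waves attract as well.

\begin{theorem}[Plane waves on the spatial quarter-plane]\label{qp-t}
Let $\alpha>1$, $a,k_1,k_2>0$, $G=ae^{i(k_1x+k_2y)}$ and $\omega=-k_1^2-k_2^2-a^{2\sigma}$. Suppose that $u_0-G\in H^2\cap H^1_0(\R_+^2)$. Then the NLS equation in \eqref{ibvp}, posed on $\R_+^2$ with initial data $u_0$ and Dirichlet data $e^{i\omega t}G$ on both sides, has a unique solution with $w:=e^{-i\omega t}u-G\in C([0,\infty);H^2\cap H^1_0)\cap C^1([0,\infty);L^2)$. The normal derivative of $w$ belongs to $L^2(\p\R_+^2\times\R_+)$, and $w(t)\to0$ in $L^p$ on bounded sets for every $p<\infty$.
\end{theorem}

For $\omega<0$, Theorem \ref{main-t} rests on a nonnegative functional $\E$ which measures the distance from $u$ to a superposition of $U$ and the rarefaction wave, and satisfies
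\begin{equation}\label{key}
\E'(t)+\frac{m}{a^2}\no{u_x(t)-ce^{i\omega t}}_{L^2(\Gamma)}^2\leq C\big(t^{-4/3}+\eps(t)\big)\big(1+\E(t)\big).
\end{equation}
Although the equation is conservative, $\E$ dissipates for two reasons. In the interior, the reference flow expands. On the boundary, it enters the domain, and the fluxes of mass, momentum and energy combine into a negative square.

The functional is a relative entropy in the sense of Dafermos \cite{da} and DiPerna \cite{di}. For Schr\"odinger equations and capillary fluids, such functionals are known as modulated or relative energies \cite{lz,glt}. The superposition of a boundary layer and a smoothed rarefaction wave is borrowed from the study of the viscous inflow problem by Matsumura and Nishihara \cite{mn}, and the use of momentum to bound the Neumann value goes back to \cite{cb,sb}. The new point is that these ingredients combine into the estimate \eqref{key}, with no viscosity and no smallness. For $\omega>0$ there is no flow, and we use a virial estimate instead.

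Several questions remain open. We do not treat $\omega>0$ for $\alpha\neq3$, and at $\omega=0$ we obtain only convergence in the mean. The focusing equation and data with several frequencies require other ideas. On the quarter-plane, a start from rest would require a reference flow describing the interaction of two rarefaction waves.

\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{est-s} contains the relative energy and virial estimates. In Section \ref{asy-s}, we deduce Theorems \ref{main-t} and \ref{qp-t}. Theorem \ref{dn-t} is proved in Section \ref{dn-s} by means of one higher conservation law. Global existence is established in Appendix \ref{gwp-s}, and the unique continuation argument behind the local convergence is given in Appendix \ref{uc-s}.

\section{Estimates for the Neumann boundary value}\label{est-s}

Throughout, $v=e^{-i\omega t}u$, $\rho=|v|^2$ and $j=\Im(\bar vv_x)$, so that
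\begin{equation}\label{v-eq}
iv_t+\Delta v=(\rho^\sigma+\omega)v,\qquad v|_\Gamma=a+h.
\end{equation}
Constants may depend on the parameters and the data, but not on time. A \emph{weight} is a smooth real function of $(x,t)$ which is bounded, together with its derivatives, on bounded time intervals.

We first record the conservation laws. Let $w\in C_tH^2\cap C^1_tL^2$ have its trace in $C^1_tL^2(\Gamma)$ and satisfy $iw_t+\Delta w=X$. For a weight $k$,
\begin{equation}\label{pre}
\frac d{dt}\int_\Omega k\Im(\bar ww_x)=\int_\Omega\Big(k_t\Im(\bar ww_x)+\Im\big[\bar w_t(2kw_x+k_xw)\big]\Big)-\int_\Gamma k\Im(\bar ww_t).
\end{equation}
This follows by integrating the term $w_{xt}$ by parts. Here and in similar identities below, the calculation is justified by mollifying in $t$. Substituting $w_t=i(\Delta w-X)$ and integrating by parts again, we find
\begin{equation}\label{mom}
\begin{aligned}
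\frac d{dt}\int_\Omega k\Im(\bar ww_x)
&=\int_\Omega\Big(k_t\Im(\bar ww_x)+2k_x|w_x|^2+\tfrac12k_{xx}(|w|^2)_x+\Re\big[\bar X(2kw_x+k_xw)\big]\Big)\\
&\quad+\int_\Gamma\Big(k\big(|w_x|^2-|w_y|^2-\Im(\bar ww_t)\big)+\tfrac12k_x(|w|^2)_x\Big).
\end{aligned}
\end{equation}
For $w=v$, the term containing $X$ equals $\int_\Omega\sigma k_xF(\rho)-\int_\Gamma k(F(\rho)+\omega\rho)$. The mass identity with a weight $\chi$ and the energy identity are
\begin{gather}
\frac d{dt}\int_\Omega\chi\rho=\int_\Omega(\chi_t\rho+2\chi_xj)+2\int_\Gamma\chi j,\label{mass}\\
H'=-2\int_\Gamma\Re(\bar v_xv_t),\qquad H:=\int_\Omega\big(|\nabla v|^2+F(\rho)+\omega\rho\big).\label{en}
\end{gather}

\begin{lemma}\label{id-l}
For weights $k,b$, the functional $\mathcal L=\int_\Omega\big(|v_x-ikv|^2+|v_y|^2+F(\rho)-b\rho\big)$ satisfies
\begin{equation}\label{id}
\begin{aligned}
\mathcal L'=\int_\Gamma B_\omega-\int_\Omega\Big(&4k_x|v_x-ikv|^2+2\sigma k_xF(\rho)+k_{xx}\rho_x\\
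&+2(k_t+2kk_x+b_x)(j-k\rho)+(b_t+2kb_x)\rho\Big),
\end{aligned}
\end{equation}
where
\begin{equation*}
B_\omega=-2k\big(|v_x|^2-|v_y|^2-\Im(\bar vv_t)-F(\rho)-\omega\rho\big)+2(k^2-b-\omega)j-k_x\rho_x-2\Re(\bar v_xv_t).
\end{equation*}
\end{lemma}

\begin{proof}
We have $\mathcal L=H-2\int_\Omega kj+\int_\Omega(k^2-b-\omega)\rho$. Apply \eqref{mom}--\eqref{en} and use
\begin{equation}\label{square}
|v_x|^2=|v_x-ikv|^2+2kj-k^2\rho
\end{equation}
in the interior terms.
\end{proof}

\begin{lemma}[Stationary profile]\label{U-l}
We have $Q(a^2)\geq0$, and the solution of \eqref{U} is bounded and has no zeros on $[0,\infty)$. Let $r=|U|^2$ and $U'/U=q+iK$ with $q,K$ real. Then $r\geq r_\infty$ and
\begin{equation}\label{U-id}
K=\frac mr,\qquad r'=2qr,\qquad K'=-2qK\geq0,\qquad q'+q^2=r^\sigma+\omega+K^2.
\end{equation}
If $r_\infty<a^2$, then $q<0$. If $\omega<0$, then
\begin{equation}\label{U-dec}
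|r-r_\infty|+|K-k_\infty|\lesssim(1+x)^{-2},\qquad |q|+|q'|+|q''|\lesssim(1+x)^{-3}.
\end{equation}
\end{lemma}

\begin{proof}
Direct substitution gives $Q(r_\infty)=Q'(r_\infty)=0$ and $Q''(r)=(\sigma+2)r^\sigma+2\omega$. If $r_\infty=a^2$, then $c=iak_\infty$ and $U=ae^{ik_\infty x}$, so all claims are clear.

If $r_\infty<a^2$, then $Q''$, and hence $Q$, is positive on $(r_\infty,\infty)$. The solution of $r'=-2\sqrt{Q(r)}$ with $r(0)=a^2$ decreases to $r_\infty$ without reaching it. The function $R=\sqrt r$ satisfies $(R')^2=Q(r)/r$, and therefore $R''=(r^\sigma+\omega+m^2/r^2)R$. Thus $U=R\exp(i\int_0^xm/r)$, which gives \eqref{U-id}. When $\omega<0$, the zero of $Q$ at $r_\infty>0$ is exactly triple, so $r-r_\infty\simeq(1+x)^{-2}$. The remaining bounds follow from $r'=-2\sqrt{Q(r)}$, $r''=2Q'(r)$ and $r'''=2Q''(r)r'$.
\end{proof}

Suppose now that $\omega<0$. We round off the two corners of the rarefaction wave on the scale $\ell=t^{1/3}$. Fix a smooth nondecreasing $\Theta$ with $\Theta(z)=0$ for $z\leq1$ and $\Theta(z)=z$ for $z\geq2$. Choose $t_0\geq1$ such that $4\ell<(\xi_1-\xi_0)t$ for $t\geq t_0$, and define
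\begin{equation*}
\lambda(x,t)=\begin{cases}
\xi_0+\frac\ell t\,\Theta\big(\frac{x-\xi_0t}{\ell}\big), & x\leq\frac12(\xi_0+\xi_1)t,\\[1mm]
\xi_1-\frac\ell t\,\Theta\big(\frac{\xi_1t-x}{\ell}\big), & x\geq\frac12(\xi_0+\xi_1)t.
\end{cases}
\end{equation*}
This function is smooth and nondecreasing in $x$, takes values in $[\xi_0,\xi_1]$, and equals $\xi_0$ for $x\leq\ell$. Outside the set $\Sigma_t=[\xi_0t,\xi_0t+2\ell]\cup[\xi_1t-2\ell,\xi_1t]$, it coincides with $\xi_0$, $x/t$ or $\xi_1$. Differentiating the definition, we obtain
\begin{equation}\label{lam}
|\lambda_t+\lambda\lambda_x|+|\lambda_{xxx}|\lesssim t^{-5/3}\mathbf 1_{\Sigma_t},\qquad
|\lambda_{xx}|\lesssim t^{-4/3}\mathbf 1_{\Sigma_t},\qquad
\frac{\lambda-\xi_0}{x}+\lambda_x\lesssim t^{-1}\mathbf 1_{\{x\geq\ell\}}.
\end{equation}
Set
\begin{equation*}
\tilde k=\fk(\lambda)-k_\infty,\qquad \tilde b=\fb(\lambda)-r_\infty^\sigma,\qquad k=K+\tilde k,\qquad \beta=r^\sigma+\tilde b.
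\end{equation*}
Then $k_x\geq0$ and $\beta\geq0$, and $\beta=O(x^{-2})$ for $x\geq\xi_1t$. The \emph{relative energy} is
\begin{equation*}
\E(t)=\int_\Omega\Big(|Dv|^2+|v_y|^2+\F(\rho,\beta)\Big),\qquad Dv:=v_x-(q+ik)v.
\end{equation*}
Since $\beta$ is bounded and $F$ is superlinear, $\rho\lesssim1+\F(\rho,\beta)$. Hence, for every function $A(x)$,
\begin{equation}\label{crude}
\int_\Omega|A|\big(1+\rho+|\nabla v|^2\big)\lesssim\no A_{L^1}+\no A_{L^\infty}\E.
\end{equation}

\begin{theorem}[Relative energy estimate]\label{re-t}
If $\omega<0$, then for $t\geq t_0$,
\begin{equation}\label{re}
\E'+K(0)\no{v_x-c}_{L^2(\Gamma)}^2+\int_\Omega k_x\Big(4|Dv|^2+2\sigma\F(\rho,\beta)\Big)\leq C\big(t^{-4/3}+\eps\big)(1+\E).
\end{equation}
\end{theorem}

\begin{proof}
We use Lemma \ref{id-l} with $b=\beta-q'-q^2$. Since $|v_x-ikv|^2=|Dv|^2+q\rho_x-q^2\rho$, an integration by parts gives
\begin{equation*}
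\E=\mathcal L+\int_\Gamma q\rho+\int_\Omega F^*(\beta).
\end{equation*}
Introduce the residuals
\begin{gather*}
A_1=k_t+2kk_x+b_x,\qquad A_2=\beta_t+2k\beta_x+2\sigma\beta k_x,\\
A_3=k_{xxx}+4(qk_x)_x+4q^2k_x+2(q'+q^2)'k.
\end{gather*}
In \eqref{id}, express $|v_x-ikv|^2$ through $|Dv|^2$, write $F(\rho)=\F(\rho,\beta)+\beta\rho-F^*(\beta)$, and integrate the resulting term $(k_{xx}+4qk_x)\rho_x$ by parts. Using also
\begin{equation*}
\p_tF^*(\beta)+2\sigma k_xF^*(\beta)=\beta^{1/\sigma}A_2-2\big(kF^*(\beta)\big)_x,
\end{equation*}
we arrive at the identity
\begin{equation}\label{re-id}
\E'+\int_\Omega k_x\big(4|Dv|^2+2\sigma\F\big)=\int_\Gamma\mathcal B-\int_\Omega\Big(2A_1(j-k\rho)+A_2(\rho-\beta^{1/\sigma})-A_3\rho\Big),
\end{equation}
where $\mathcal B=B_\omega+q\rho_t+(k_{xx}+4qk_x)\rho+2kF^*(\beta)$.

\medskip
\noindent\textit{Estimation of the boundary term.}
Near $\Gamma$ we have $k=K$ and $\beta=r^\sigma$. By \eqref{U-id}, at $x=0$,
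\begin{equation*}
k^2-b-\omega=2K^2,\quad k_{xx}+4qk_x=-2K(q'+2q^2),\quad F^*(\beta)=\sigma F(a^2),\quad c=a(q+iK).
\end{equation*}
Suppose first that $h=0$. Then $j=a\Im v_x$ and $\rho_x=2a\Re v_x$ on $\Gamma$, so
\begin{equation*}
B_\omega=-2K\Big(|v_x-c|^2-a^2(q^2+K^2+\omega)-F(a^2)\Big).
\end{equation*}
Adding the other terms and using the last identity in \eqref{U-id}, we get
\begin{equation*}
\mathcal B=-2K\Big(|v_x-c|^2+a^2\big(q'+q^2-K^2-\omega-a^{2\sigma}\big)\Big)=-2K|v_x-c|^2.
\end{equation*}
In general, $h$ is bounded by \eqref{data}, and it changes $\mathcal B$ by at most $C(|h|+|h_t|)(1+|v_x|)+C|h_y|^2$. Since $K(0)>0$ and $\eps$ is bounded, it follows that
\begin{equation}\label{bd}
\int_\Gamma\mathcal B\leq-K(0)\no{v_x-c}_{L^2(\Gamma)}^2+C\eps.
\end{equation}

\medskip
\noindent\textit{Estimation of the residuals.}
By \eqref{U-id}, all three residuals vanish if $\tilde k$ and $\tilde b$ are replaced by zero. For $A_3$, this uses only $K'=-2qK$. On the other hand, \eqref{fan} gives
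\begin{equation*}
\fb'=-(2\fk-\xi)\fk',\qquad 2\sigma\fb=(2\fk-\xi)^2\qquad\text{on }[\xi_0,\xi_1].
\end{equation*}
Therefore, with $\hat K=K-k_\infty$ and $\hat b=r^\sigma-r_\infty^\sigma$,
\begin{align*}
A_1&=\fk'(\lambda)(\lambda_t+\lambda\lambda_x)+2(\hat K\tilde k)_x,\\
A_2&=\fb'(\lambda)(\lambda_t+\lambda\lambda_x)+2\hat K\tilde b_x+2\hat b'\tilde k+2\sigma\big(\hat b\tilde k_x+\hat K'\tilde b\big),\\
A_3&=\tilde k_{xxx}+4(q\tilde k_x)_x+4q^2\tilde k_x+2(q'+q^2)'\tilde k.
\end{align*}
In view of \eqref{U-dec} and \eqref{lam}, each of these is bounded by a multiple of
\begin{equation*}
t^{-5/3}\mathbf 1_{\Sigma_t}+t^{-1}x^{-2}\mathbf 1_{\{x\geq\ell\}},
\end{equation*}
whose norms in $L^1$ and $L^\infty$ are $O(t^{-4/3})$. By \eqref{crude}, the last integral in \eqref{re-id} is $O(t^{-4/3}(1+\E))$. Together with \eqref{bd}, this proves \eqref{re}.
\end{proof}

For $\omega>0$ we have $K=0$, and the above mechanism disappears. It is replaced by the repulsion which $U$ exerts on the perturbation $v-U$. The difficulty is that this perturbation is not small.

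\begin{theorem}[Virial estimate]\label{vir-t}
If $\alpha=3$ and $\omega>0$, then
\begin{equation*}
\sup_{t\geq0}\no{v(t)}_{H^1(\Omega)}^2+\int_0^\infty\no{v_x-c}_{L^2(\Gamma)}^2dt<\infty.
\end{equation*}
\end{theorem}

\begin{proof}
By scaling, we may assume that $\omega=1$. Then $U=\sqrt2/\sinh z$, where $z=x+x_0$ and $x_0>0$ is determined by $a$. The function $w=v-U$ equals $h$ on $\Gamma$ and, with $w_1=\Re w$, satisfies
\begin{equation*}
iw_t+\Delta w=w+\p_{\bar w}W,\qquad W=U^2|w|^2+\tfrac12\big(2Uw_1+|w|^2\big)^2.
\end{equation*}
For a large $\Lambda$, we use the bounded weight
\begin{equation*}
\psi(z)=\int_0^z\frac{s^{1/2}\,ds}{(1+s/\Lambda)^2},\qquad\text{and set}\qquad \tau=-\frac{\psi U'}{\psi'U}=\frac{\psi}{\psi'}\coth z.
\end{equation*}
Apply \eqref{mom} with $k=\psi$, noting that $2\Re(\overline{\p_{\bar w}W}\,w_x)=\frac d{dx}W-U'\p_UW$. This gives
\begin{equation}\label{vir}
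\frac d{dt}\int_\Omega\psi\Im(\bar ww_x)\geq\frac{\psi(x_0)}2\no{w_x}_{L^2(\Gamma)}^2-C\eps+\int_\Omega\Big(2\psi'|w_x|^2+\tfrac12\psi''(|w|^2)_x+\psi'M\Big),
\end{equation}
where $M=\Re(\bar w\,\p_{\bar w}W)-W+\tau U\p_UW$. Explicitly,
\begin{equation*}
M=\tfrac12|w|^4+(2\tau+1)Uw_1|w|^2+2\tau U^2\big(|w|^2+2w_1^2\big)\geq-\frac{4\tau^2-8\tau+1}{\sinh^2z}\,w_1^2,
\end{equation*}
where we completed the square in the first two terms and used $|w|\geq|w_1|$ in the third. We claim that, for $\Lambda$ large enough,
\begin{equation}\label{num}
\big(4\tau^2-8\tau+1\big)_+\,\frac{z^2}{\sinh^2z}\leq\frac14,\qquad z>0.
\end{equation}

Assume \eqref{num} for the moment. As in \cite{kmm}, let $Z=\sqrt{\psi'}\,w$ and $\gamma=\psi''/\psi'$. The first two terms in the last integral of \eqref{vir} equal $2|Z_x|^2-\frac12\gamma(|Z|^2)_x$. Moreover, $\gamma'=-\frac1{2z^2}+\frac2{(\Lambda+z)^2}\geq-\frac1{2z^2}$. Hence that integral is at least
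\begin{equation*}
\int_\Omega\Big(2|Z_x|^2-\frac{|Z|^2}{2z^2}\Big)-C\eps=2\int_\Omega\Big|Z_x-\frac Z{2z}\Big|^2-\frac1{x_0}\int_\Gamma|Z|^2-C\eps\geq-C'\eps.
\end{equation*}
Let $I(T)=\int_0^T\no{w_x}_{L^2(\Gamma)}^2dt$. Integrating \eqref{vir}, we obtain $I(T)\lesssim1+\no{w(T)}_{H^1}^2\lesssim1+H(T)$. On the other hand, \eqref{en} and \eqref{data} give $H(T)\lesssim1+I(T)^{1/2}$. Thus $I$ and $H$ are bounded, as desired.

\medskip
\noindent\textit{Proof of \eqref{num}.}
Let $\tau_0=\frac23z\coth z$. Since $\tau_0\leq\tau\leq(1+z/\Lambda)^2\tau_0$, the left side of \eqref{num} converges uniformly, as $\Lambda\to\infty$, to its value for $\tau=\tau_0$. It suffices to bound that value by $0.22$.

The roots of $4\tau^2-8\tau+1$ are $1\pm\frac{\sqrt3}2$, and $\tau_0\geq\frac23$. Hence the positive part is at most $4\tau_0(\tau_0-1.866)_+$. This vanishes for $z\leq2.7$, because $\tau_0$ is increasing and $\coth2.7<1.01$. For $z\geq2.7$, we have $\tau_0\leq0.674z$ and $\sinh^{-2}z\leq4.04e^{-2z}$. The quantity in question is then at most
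\begin{equation*}
7.35\,\big(z^3e^{-5z/6}\big)\big((z-2.76)_+e^{-7z/6}\big)\leq7.35\cdot(3.6/e)^3\cdot\tfrac67e^{-4.22}<0.22,
\end{equation*}
where each of the two factors was replaced by its maximum.
\end{proof}

\section{Asymptotic analysis: proof of Theorems \ref{main-t} and \ref{qp-t}}\label{asy-s}

Existence and uniqueness are given by Proposition \ref{gwp-p}. To pass from the boundary to the interior, we use the following result, which is proved in Appendix \ref{uc-s}. We write $\mathcal N(u)=|u|^{2\sigma}u$.

\begin{proposition}\label{conv-p}
Let $\Omega$ be either $\R_+\times\T$ or the sector $\{|y|<x\}\subset\R^2$, and let $G\in L^\infty(\Omega)$. Suppose that, for every $L$, the function $w$ belongs to $C([0,\infty);H^2(\Omega_L))\cap L^\infty(\R_+;H^1(\Omega_L))$, and that
\begin{equation*}
iw_t+\Delta w=\mathcal N(G+w)-\mathcal N(G)+\omega w.
\end{equation*}
If the trace and the normal derivative of $w$ belong to $L^2(\p\Omega\times\R_+)$, then $w(t)\to0$ in $L^p(\Omega_L)$ as $t\to\infty$, for all $L>0$ and $2\leq p<\infty$.
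\end{proposition}

\noindent\textit{Proof of Theorem \ref{main-t}, parts \textnormal{(i)} and \textnormal{(ii)}.}
Let $\omega<0$. As $t^{-4/3}+\eps$ is integrable on $[t_0,\infty)$, Theorem \ref{re-t} and Gronwall's inequality give
\begin{equation}\label{all}
\sup_{t\geq t_0}\E(t)+\int_{t_0}^\infty\no{v_x-c}_{L^2(\Gamma)}^2dt+\int_{t_0}^\infty\!\!\int_\Omega k_x\big(|Dv|^2+\F(\rho,\beta)\big)\,dt<\infty.
\end{equation}
By \eqref{crude}, $v$ is bounded in $H^1(\Omega_L)$ for every $L$. For $\omega>0$, the bounds on $v_x-c$ and on the $H^1$ norm are those of Theorem \ref{vir-t}. In both cases, Proposition \ref{conv-p} applies with $G=U$ and $w=v-U$, and \eqref{main-i} follows.

For $\omega<0$, the functions $q$, $k-\fk(x/t)$ and $\beta-\fb(x/t)$ are bounded in $L^1\cap L^\infty(\R_+)$, uniformly in $t\geq t_0$. Hence \eqref{main-ii} follows from \eqref{all} and \eqref{crude}. Finally, since $a\Im c=m$, identity \eqref{mass} gives
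\begin{equation*}
\frac d{dt}\no v_{L^2(\Omega)}^2=2m+O\big(\no{v_x-c}_{L^2(\Gamma)}+\eps\big),
\end{equation*}
and the Cauchy--Schwarz inequality yields the asymptotics of the mass.

\medskip
\noindent\textit{Proof of Theorem \ref{main-t}, part \textnormal{(iii)}.}
Let $\omega=0$ and $\delta>0$. We compare the solution with the reference flow for the frequency $-\delta$, whose associated objects are denoted by $U_\delta,c_\delta,K_\delta,\E_\delta$. The interior terms in \eqref{id} do not contain $\omega$, while
\begin{equation*}
B_0=B_{-\delta}-2\delta j+2\delta k\rho.
\end{equation*}
By \eqref{mass}, the term $-2\delta j$ is canceled upon passing to $\widetilde\E=\E_\delta+\delta\no v_{L^2(\Omega)}^2\geq0$. Moreover, once $\ell\geq L$, we have $k=K_\delta$ and $Dv=U_\delta(v/U_\delta)_x$ on $\Omega_L$. Thus the proof of Theorem \ref{re-t} gives, for large $t$,
\begin{multline*}
\widetilde\E'+K_\delta(0)\no{v_x-c_\delta}_{L^2(\Gamma)}^2+4\int_{\Omega_L}K_\delta'|U_\delta|^2\big|(v/U_\delta)_x\big|^2\\
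\leq2\delta a^2K_\delta(0)+C_\delta\big(t^{-4/3}+\eps\big)\big(1+\widetilde\E\big).
\end{multline*}
Gronwall's inequality shows that $\widetilde\E=O(t)$. Consequently, the integral of the last term up to time $T$ is $o(T)$. By \eqref{U-id}, $K_\delta'|U_\delta|^2=2a^2K_\delta(0)|q_\delta|$, where $q_\delta=\Re(U_\delta'/U_\delta)$. Dividing by $K_\delta(0)$, we obtain
\begin{equation*}
\limsup_{T\to\infty}\frac1T\int_0^T\Big(\no{v_x-c_\delta}_{L^2(\Gamma)}^2+8a^2\int_{\Omega_L}|q_\delta|\,\big|(v/U_\delta)_x\big|^2\Big)dt\leq2\delta a^2.
\end{equation*}
As $\delta\to0$, we have $c_\delta\to c$ and hence $U_\delta\to U$ in $C^1([0,L])$. By Lemma \ref{U-l}, $|q_\delta|$ is then bounded below on $[0,L]$, uniformly for small $\delta$. Since $v/U_\delta=1+h/a$ on $\Gamma$, Poincar\'e's inequality bounds the upper limit of the time average of $\no{v-U_\delta}_{L^2(\Omega_L)}^2$ by $C_L\delta$. Letting $\delta\to0$ completes the proof. \hfill$\square$

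\medskip
\noindent\textit{Proof of Theorem \ref{qp-t}.}
The function $V=e^{-i(k_1x+k_2y+\omega t)}u$ equals $a$ on the boundary and satisfies
\begin{equation*}
V_t=-iX-2k_1V_x-2k_2V_y,\qquad X:=-\Delta V+\big(|V|^{2\sigma}-a^{2\sigma}\big)V.
\end{equation*}
The relative energy is now $\E=\int_{\R_+^2}\big(|\nabla V|^2+\F(|V|^2,a^{2\sigma})\big)$. Both $\F$ and the tangential derivative of $V$ vanish on the boundary. Therefore,
\begin{equation}\label{qp-id}
\begin{aligned}
\E'=2\Re\int_{\R_+^2}\bar XV_t&=-4\Re\int_{\R_+^2}\bar X(k_1V_x+k_2V_y)\\
&=-2k_1\int_{\{x=0\}}|V_x|^2-2k_2\int_{\{y=0\}}|V_y|^2.
\end{aligned}
\end{equation}
Hence the normal derivative of $w=e^{i(k_1x+k_2y)}(V-a)$ is square integrable. Also, $\E$ is bounded, so $w$ is bounded in $H^1$ on bounded sets. After a rotation by $\pi/4$, Proposition \ref{conv-p} gives the convergence. \hfill$\square$

\section{A higher conservation law: proof of Theorem \ref{dn-t}}\label{dn-s}

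Formula \eqref{table} is \eqref{U} for $\sigma=1$; in the second case, $Q(r)=\frac12(r-r_\infty)^3$. We already know that $v(t)\to U$ in $L^2(0,L)$. By interpolation, it suffices to show that $v$ remains bounded in $H^2(0,L)$.

By \eqref{crude} and \eqref{all}, or by Theorem \ref{vir-t}, $v$ is bounded in $H^1$ on unit intervals, uniformly in their position and in $t$. In particular, $v$ is bounded. Let $d(t)=|v_x(0,t)-c|$, so that $d\in L^2(\R_+)$, and set
\begin{equation*}
\Phi=\tfrac12\rho^2+\omega\rho,\qquad e=|v_x|^2+\Phi,\qquad \Pi=|v_x|^2-\Im(\bar vv_t)-\Phi.
\end{equation*}
Integrals are over $\R_+$, and $j_0,\Pi_0$ denote the values of $j,\Pi$ at $x=0$. By \eqref{mom} and \eqref{mass}, $\frac d{dt}\int\rho=2j_0$ and $\frac d{dt}\int j=\Pi_0$.

\medskip
\noindent\textit{The conservation law.}
We need the boundary flux of the classical conservation law of Zakharov and Shabat \cite{zs} at the level of $H^2$. Write $\equiv$ for equality up to $O\big((|h'|+|h''|)(1+d)\big)$. We claim that
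\begin{align}
\frac d{dt}\Big(\int|v_t|^2-2\Im\big(\bar h'v_x(0,t)\big)\Big)&\equiv\int\rho_t(2\Pi-2e+4\Phi),\label{c1}\\
\frac d{dt}\int j^2&=-\int\rho_t\Pi+2j_0\Pi_0,\label{c2}\\
\frac d{dt}\int\rho e&\equiv\int\rho_t(4\Phi-2e)+2j_0\Pi_0.\label{c3}
\end{align}
Identity \eqref{c1} is the mass identity for $v_t$, whose interior term is $-2\rho_t\Im(\bar vv_t)$. For the other two, \eqref{v-eq} gives
\begin{equation*}
\rho_t=-2j_x,\qquad 2\Im(\bar v_xv_t)=\big(|v_x|^2-\Phi\big)_x.
\end{equation*}
As in \eqref{pre}, $\frac d{dt}\int j^2=2\Im\int\bar v_t(2jv_x+j_xv)-2j\Im(\bar vv_t)|_{x=0}$, and one integration by parts yields \eqref{c2}. Next, $\frac d{dt}\int\rho e\equiv\int\rho_te-2\int\rho_x\Re(\bar v_xv_t)$. The algebraic identity $\rho_x\Re(\bar v_xv_t)=\rho_t|v_x|^2+2j\Im(\bar v_xv_t)$ shows that
\begin{equation*}
\int\rho_x\Re(\bar v_xv_t)\equiv\int\rho_t\big(\tfrac32e-2\Phi\big)-j_0\Pi_0,
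\end{equation*}
which proves \eqref{c3}. Consequently, the quantity
\begin{equation*}
\mathcal I=\int\Big(|v_t|^2+2j^2-\rho e-2mj-\Pi_\infty\rho\Big)+2m\Pi_\infty t-2\Im\big(\bar h'v_x(0,t)\big)
\end{equation*}
satisfies $\mathcal I'\equiv2(j_0-m)(\Pi_0-\Pi_\infty)$. By \eqref{U}, $a\Im c=m$ and $|c|^2-\frac12a^4-\omega a^2=\Pi_\infty$. Hence $|j_0-m|\lesssim d+\eps$ and $|\Pi_0-\Pi_\infty|\lesssim d+d^2+\eps$, so that
\begin{equation}\label{I-der}
|\mathcal I'|\leq g\,(1+d),\qquad g:=C\big(d^2+\eps+|h''|\big)\in L^1(\R_+).
\end{equation}

We will show that there is a bounded real function $\theta(x,t)$ such that, for large $t$,
\begin{equation}\label{I-co}
\mathcal I=\no Y_{L^2}^2+O(1+d),\qquad Y:=iv_t-\theta v.
\end{equation}
This finishes the proof. Indeed, \eqref{v-eq} gives $\no v_{H^2(0,L)}\leq C_L(1+\no Y_{L^2})$, and in particular $d\lesssim1+\no Y_{L^2}$. Then \eqref{I-der}, \eqref{I-co} and Gronwall's inequality show that $\no Y_{L^2}$ is bounded.

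If $\omega>0$, then $m=\Pi_\infty=0$, and \eqref{I-co} holds with $\theta=0$ by Theorem \ref{vir-t}. It remains to consider $\omega<0$.

\medskip
\noindent\textit{Expansion around the rarefaction wave.}
On $[\xi_0,\xi_1]$, define the polynomials $\theta=\fk^2+\fb+\omega$ and
\begin{align*}
\kappa_0&=\theta^2-4\fk^2\theta+2\fk^2\fb+\tfrac12\fb^2-\Pi_\infty, & \kappa_1&=4\fk\theta+2\fk\fb-2m,\\
\kappa_2&=-\fb^2(\theta+2\fk^2), & \kappa_3&=\fk\fb^2(2\theta+4\fk^2+\fb).
\end{align*}
At $\xi_0$, we have $\theta=\kappa_0=\kappa_1=0$ and $\kappa_3=2m\Pi_\infty$. At $\xi_1$, we have $\kappa_2=\kappa_3=0$. Let $\fs=2\fk-\xi$. Using $\fk'=\frac13$, $\fb=\frac12\fs^2$ and $\fb'=-\frac13\fs$, we compute
\begin{equation}\label{kap}
\begin{gathered}
\kappa_1'=\tfrac13\big(4\theta+(2\fk-\fs)(4\fk-\fs)\big),\qquad \kappa_0'=-\big(\fk+\tfrac12\fs\big)\kappa_1',\\
\kappa_2'=\tfrac12\fb\fs\,\kappa_1',\qquad \kappa_3'=\tfrac12\fb(\fb-2\fk\fs)\kappa_1'.
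\end{gathered}
\end{equation}
From now on, all these functions are evaluated at $\xi=\lambda(x,t)$. Let $R=|v_x-i\fk v|^2+(\rho-\fb)^2$. By \eqref{U-dec}, $R\lesssim|Dv|^2+\F(\rho,\beta)+(1+x)^{-4}$. Since $\lambda_x\leq3k_x$, the bounds \eqref{all} and \eqref{lam} imply
\begin{equation}\label{R}
\sup_{t\geq t_0}\int R+\int_{t_0}^\infty\!\!\int\lambda_xR\,dt<\infty.
\end{equation}

By \eqref{v-eq},
\begin{equation*}
|v_t|^2=|Y|^2+2\theta\big(|v_x|^2-\tfrac12\rho_{xx}+\rho^2+\omega\rho\big)-\theta^2\rho.
\end{equation*}
As $\theta$ vanishes near $x=0$, we have $\int\theta\rho_{xx}=\int\theta_{xx}\rho=O(1)$. Using also \eqref{square} with $k=\fk$, and \eqref{R}, we find $\mathcal I=\no Y_{L^2}^2+\int P+2m\Pi_\infty t+O(1+d)$, where
\begin{equation*}
P=(2\theta-\rho)(2\fk j-\fk^2\rho)+2\theta(\rho^2+\omega\rho)-\theta^2\rho+2j^2-\tfrac12\rho^3-\omega\rho^2-2mj-\Pi_\infty\rho.
\end{equation*}
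The first-order Taylor polynomial of $P$ in $(\rho,j)$ at the point $(\fb,\fk\fb)$ is $\kappa_0\rho+\kappa_1j+\kappa_2$. Since $\rho$ is bounded, the remainder is $O\big((\rho-\fb)^2+(j-\fk\fb)^2\big)=O(R)$. Thus \eqref{I-co} reduces to the boundedness of
\begin{equation*}
\mathcal J=\int(\kappa_0\rho+\kappa_1j+\kappa_2)+2m\Pi_\infty t.
\end{equation*}

\medskip
\noindent\textit{Estimation of $\mathcal J$.}
We apply \eqref{mom} and \eqref{mass}. There are no boundary terms, because $\kappa_0$ and $\kappa_1$ vanish near $x=0$. By \eqref{lam} and \eqref{crude}, replacing $\lambda_t$ by $-\lambda\lambda_x$ and discarding $\int\rho\,\p_x^3\kappa_1$ causes an error $O(t^{-4/3})$. Hence, by \eqref{kap} and \eqref{square},
\begin{align*}
\mathcal J'&=\int\lambda_x\Big(-\lambda(\kappa_0'\rho+\kappa_1'j+\kappa_2')+2\kappa_0'j+\kappa_1'\big(2|v_x|^2+\tfrac12\rho^2\big)\Big)+2m\Pi_\infty+O(t^{-4/3})\\
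&=\int\lambda_x\kappa_1'\Big(2|v_x-i\fk v|^2+\tfrac12(\rho-\fb)^2\Big)+\int\lambda_x\kappa_3'+2m\Pi_\infty+O(t^{-4/3}).
\end{align*}
Now $\int\lambda_x\kappa_3'=\kappa_3(\xi_1)-\kappa_3(\xi_0)=-2m\Pi_\infty$. By \eqref{R}, $\mathcal J'$ is therefore integrable on $[t_0,\infty)$. This proves \eqref{I-co}, and with it Theorem \ref{dn-t}. \hfill$\square$

\appendix

\section{Global solutions of the initial-boundary value problems}\label{gwp-s}

The arguments of this appendix are standard. The first one uses frequency-dependent time intervals, as in \cite{bgt}.

\begin{lemma}\label{str-l}
Let $I$ be a bounded interval and let $\mathbb Y=\T$ or $\R$. Suppose that $\zeta\in L^\infty(I;H^1(\R\times\mathbb Y))$ and $(i\p_t+\Delta)\zeta\in L^\infty(I;L^2)$. Then $\zeta\in L^p(I;L^\infty)$ for every $p<\infty$.
\end{lemma}

\begin{proof}
Let $\zeta_N$, $N=1,2,4,\ldots$, be the Littlewood--Paley pieces of $\zeta$. The one-dimensional Strichartz estimate $\|e^{it\p_x^2}f\|_{L^4_tL^\infty_x}\lesssim\no f_{L^2}$ (see \cite{ca}), Plancherel's theorem in $y$ and Minkowski's inequality give $\|e^{it\Delta}f\|_{L^4_tL^\infty_xL^2_y}\lesssim\no f_{L^2}$. On an interval $J$ of length at most $1/N$, Duhamel's formula and Bernstein's inequality in $y$ then yield $\no{\zeta_N}_{L^4(J;L^\infty)}\lesssim N^{-1/2}$. Bernstein's inequality also gives $\no{\zeta_N}_{L^\infty}\lesssim1$. Summing over $O(N)$ intervals, we obtain $\no{\zeta_N}_{L^p(I;L^\infty)}\lesssim N^{-1/p}$ for $p\geq4$, which is summable in $N$.
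\end{proof}

\begin{proposition}\label{gwp-p}
The problems of Theorems \ref{main-t} and \ref{qp-t} have unique global solutions in the classes stated there.
\end{proposition}

\begin{proof}
Write $e^{-i\omega t}u=G+w$, where $G=e^{-x}(a+h)$ in the first problem and $G$ is the plane wave in the second. Then $w$ vanishes on the boundary and
\begin{equation*}
iw_t+\Delta w=S:=\mathcal N(G+w)+\omega(G+w)-iG_t-\Delta G.
\end{equation*}
In both cases, on bounded time intervals,
\begin{equation}\label{S}
\no S_{L^2}\lesssim1+\no w_{L^2}+\no w_{L^{2\alpha}}^\alpha,\qquad \no{S_t}_{L^2}\lesssim\big(1+\no w_{L^\infty}^{2\sigma}\big)\big(1+\no{w_t}_{L^2}\big).
\end{equation}
By odd reflection, the domain of the Dirichlet Laplacian is $H^2\cap H^1_0$, which embeds in $L^\infty$. For a given $S\in W^{1,\infty}_tL^2$, the solution of the linear equation belongs to $C_tH^2\cap C^1_tL^2$ and satisfies
\begin{equation}\label{lin}
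\no{w_t(t)}_{L^2}+\no{\Delta w(t)}_{L^2}\lesssim\no{w(0)}_{H^2}+\no{S(0)}_{L^2}+\int_0^t\no{S_t}_{L^2}.
\end{equation}
Following Kato \cite{ka}, consider a large ball of $L^\infty_t(H^2\cap H^1_0)\cap W^{1,\infty}_tL^2$, with prescribed initial value and with the metric of $L^\infty_tL^2$. Since $\mathcal N$ is locally Lipschitz, \eqref{S} and \eqref{lin} show that the Duhamel map is a contraction of this ball for a short time. We obtain a unique local solution, which continues as long as its $H^2$ norm remains bounded.

The $H^1$ norm is bounded on bounded time intervals. For \eqref{ibvp}, Lemma \ref{id-l} with $k=1$ and $b=-1$ gives $\mathcal L'\leq C$, and $\mathcal L$ controls $\no v_{H^1}^2$. On the quarter-plane, \eqref{qp-id} bounds $\no{\nabla V}_{L^2}$. The Gagliardo--Nirenberg inequality for $V-a$ then gives $\no w_{L^{2\alpha}}^\alpha\lesssim\no w_{L^2}$, so \eqref{S} and Gronwall's inequality bound $\no w_{L^2}$.

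It follows that $S\in L^\infty_tL^2$. By Lemma \ref{str-l}, applied to the odd extension of $w$, the function $\no w_{L^\infty}^{2\sigma}$ is integrable in time. Now \eqref{S}, \eqref{lin} and Gronwall's inequality bound the $H^2$ norm.
\end{proof}

\section{Unique continuation from the boundary}\label{uc-s}

This appendix contains the proof of Proposition \ref{conv-p}. Let $\mathbb Y=\T$ or $\R$, so that $\Omega\subset\R_+\times\mathbb Y$. We use a Carleman estimate with a moving quadratic weight, of the type employed in \cite{ekpv}.

\begin{lemma}\label{car-l}
Let $\vartheta\in C_0^\infty(\R)$ be real and let $X=x-\vartheta(t)$. Suppose that $\zeta$ is compactly supported in $\{X<-1\}\cap\{x>-1\}$ and that $\zeta$ and $(i\p_t+\Delta)\zeta$ belong to $L^2(\R\times\mathbb Y\times\R)$. Then, for all large $\mu$,
\begin{equation*}
\big\|e^{\mu X^2/2}\zeta\big\|_{L^\infty_tL^2}\leq C_\vartheta\,\mu^{-1/2}\big\|e^{\mu X^2/2}(i\p_t+\Delta)\zeta\big\|_{L^2_tL^2}.
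\end{equation*}
\end{lemma}

\begin{proof}
By mollification, we may assume that $\zeta$ is smooth. Let $Z=e^{\mu X^2/2}\zeta$ and $f=e^{\mu X^2/2}(i\p_t+\Delta)\zeta$. Then $f=(\mathsf S+\mathsf A)Z$, where
\begin{equation*}
\mathsf S=i\p_t+\Delta+\mu^2X^2,\qquad \mathsf A=-\mu\big(2X\p_x+1-i\vartheta'X\big)
\end{equation*}
are symmetric and antisymmetric, respectively. With norms in $L^2_tL^2$, and for large $\mu$,
\begin{align*}
\no f^2\geq\langle[\mathsf S,\mathsf A]Z,Z\rangle&=\mu\no{(2\p_x-i\vartheta')Z}^2+\int\big(4\mu^3X^2-\mu\vartheta''X\big)|Z|^2\\
&\gtrsim\mu\no{Z_x}^2+\mu^3\no Z^2.
\end{align*}
At each time, $\frac12\frac d{dt}\no{Z(t)}_{L^2}^2=\Im\int(f-\mathsf AZ)\bar Z\,dxdy$. As $X$ is bounded on the support of $Z$, we conclude that
\begin{equation*}
\sup_t\no{Z(t)}_{L^2}^2\lesssim\no f\no Z+\mu\big(\no{Z_x}+\no Z\big)\no Z\lesssim\mu^{-1}\no f^2.\qedhere
\end{equation*}
\end{proof}

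\begin{proof}[Proof of Proposition \ref{conv-p}]
Let $t_n\to\infty$ and $w_n(t)=w(t_n+t)$ for $|t|\leq2$. For each $L$, the sequence $w_n$ is bounded in $L^\infty_tH^1(\Omega_L)$, and $\p_tw_n$ is bounded in $L^\infty_tH^{-1}(\Omega_L)$. By the Arzel\`a--Ascoli theorem, a subsequence converges to some $w_\infty\in L^\infty_tH^1(\Omega_L)$ in $C([-2,2];L^p(\Omega_L))$, for all $L$ and all $p<\infty$. It suffices to show that $w_\infty(0)=0$.

Both Cauchy data of $w_n$ tend to zero in $L^2(\p\Omega\times(-2,2))$. Hence the extension of $w_\infty$ by zero belongs to $L^\infty_tH^1_{\mathrm{loc}}(\R\times\mathbb Y)$. Passing to the limit in Green's formula, we see that this extension satisfies the equation across $\p\Omega$. In particular,
\begin{equation}\label{ineq}
|(i\p_t+\Delta)w_\infty|\lesssim\big(1+|w_\infty|^{2\sigma}\big)|w_\infty|\qquad\text{on }\R\times\mathbb Y\times(-2,2).
\end{equation}
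Fix $L>2$. By Lemma \ref{str-l}, applied to $w_\infty$ times a cutoff in $x$, the function $\eta(t)=1+\no{w_\infty(t)}_{L^\infty(\Omega_L)}^{2\sigma}$ belongs to $L^2(-2,2)$.

Choose $\vartheta\in C_0^\infty(-2,2)$ with $0\leq\vartheta\leq L$ and $\vartheta=L$ on $[-1,1]$. Let $\chi$ be smooth, with $0\leq\chi\leq1$, $\chi=1$ on $(-\infty,-2]$ and $\chi=0$ on $[-\frac32,\infty)$. Since $w_\infty$ vanishes outside $\Omega$, Lemma \ref{car-l} applies to $\zeta=\chi(X)w_\infty$. The commutator $[i\p_t+\Delta,\chi(X)]w_\infty$ belongs to $L^2$ and is supported where $X^2\leq4$. Thus, by \eqref{ineq},
\begin{equation*}
\big\|e^{\mu X^2/2}\zeta\big\|_{L^\infty_tL^2}\lesssim\mu^{-1/2}\Big(\no\eta_{L^2}\big\|e^{\mu X^2/2}\zeta\big\|_{L^\infty_tL^2}+e^{2\mu}\Big).
\end{equation*}
Absorbing the first term on the right and letting $\mu\to\infty$, we find that $w_\infty=0$ where $X<-2$. This includes the set $\{x<L-2,\ |t|\leq1\}$. As $L$ is arbitrary, $w_\infty(0)=0$.
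\end{proof}

\end{document}
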